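\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\O{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\M{{\mathcal M}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Moduli of Space Curves with Special Normal Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harris conjectured that a component of the Hilbert scheme of smooth curves
has the expected dimension if its image in $\M_g$ has small codimension. We
determine, up to an additive constant, how large this codimension may be for
curves in $\P^3$. Every component whose image has codimension less than
$4g/3-O(1)$ is generically smooth of the expected dimension. Tetragonal
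curves on a quadric show that the coefficient $4/3$ is best possible.
\end{abstract}

\maketitle

\section{Introduction}
We work over $\C$. Let $\HH$ be an irreducible component of the Hilbert
scheme of smooth connected curves of degree $d$ and genus $g\ge2$ in $\P^3$.
Its tangent space at a curve $C$ is contained in $H^0(N_C)$, where $N_C$ is
the normal bundle, and its dimension is at least $\chi(N_C)=4d$. Many
components have larger dimension, and Mumford \cite{Mum} found one that is
nowhere reduced.

Brill--Noether theory excludes both phenomena if $\HH$ dominates $\M_g$.
Harris conjectured, for curves in any projective space, that the dimension
remains the expected one as long as the image in $\M_g$ has small
codimension, and raised the problem of how small is enough; see \cite{Har} and
\cite[\S1E]{HM}. The threshold is expected to grow linearly with $g$. For maps
to $\P^2$ that are birational onto their images no threshold is needed
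\cite{AC}. In higher dimension, the results we know of in this direction
concern codimension at most two; they are due to Eisenbud and Harris \cite{EH}
and to Edidin \cite{Edi}. For space curves, Ein \cite{Ein} showed that there
is only one component when $d\ge g+3$. Pflueger \cite{Pfl} constructed
components of the expected dimension in codimension up to about $g$, but such
constructions do not rule out other components. In this paper, we solve the
problem for $\P^3$, up to an additive constant.

\begin{defn}
The component $\HH$ is {\it regular} if its general member satisfies
$H^1(N_C)=0$, or equivalently, if the Hilbert scheme is generically smooth of
dimension $4d$ along $\HH$. The {\it number of moduli} of $\HH$ is the
dimension of its image in $\M_g$.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $\gamma$ such that every component $\HH$ with
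more than $5g/3+\gamma$ moduli is regular.
\end{thm}

For every $g\ge9$ divisible by $3$ there is a component of dimension greater
than $4d$ with exactly $5g/3+3$ moduli (Example \ref{sharp}). So the threshold
codimension is $4g/3+O(1)$. We do not determine the best value of $\gamma$.
In terms of the Brill--Noether number $\rho=4d-3g-12$, the theorem has the
following consequence.

\begin{cor}\label{bn}
The curves of genus $g$ having a nondegenerate embedding of degree $d$ in
$\P^3$ form a locus of codimension at least $\min(-\rho,\,4g/3-\gamma-3)$ in
$\M_g$.
\end{cor}

The proof has two parts. If $\HH$ is not regular, Serre duality gives a field
of planes tangent to each of its curves. The deformations that move a curve
along these planes form a distribution of corank at most $g$ on $\HH$, and its
Lie brackets are $2\times2$ determinants. A bound of Castelnuovo type for
such determinants shows that when $\dim\HH>5g/3+2$, the distribution has a
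large integrable part, unless the curves are double covers. Each leaf sweeps
out an algebraic surface. In the second part, we go through the
classification of surfaces and count moduli.

Several ingredients have precedents. The field of planes lifts each curve to
an integral curve of a contact structure, and our distribution comes from the
way such submanifolds deform (compare \cite{Mer}). Lemmas \ref{hopf} and
\ref{ranktwo} are relatives of a lemma of Paranjape and Ramanan \cite{PR}.
Foliations were used to explain large families of non-free curves in
\cite{LRT}. We prove that leaves are algebraic by the classical counting of
jets, as in \cite{Bos}.

\section{Preliminaries}
In this section, we fix our conventions, list the classical results that we
use, and dispose of covers of small degree.

We prove Theorem \ref{main} by contradiction. Until the end of Section
\ref{ruled}, we assume that $\HH$ is not regular, and that its dimension $D$
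and number of moduli $m$ satisfy
\begin{equation}\tag{H}\label{H}
D\ge m>5g/3+\gamma.
\end{equation}
We write $x\lesssim y$ if $x-y$ is bounded above by an absolute constant that
does not depend on $\gamma$. We take $\gamma$ large compared with the finitely
many constants that occur. Then $g$ is large, since $m\le3g-3$, and any
estimate $m\lesssim5g/3$ contradicts \eqref{H}. Recall also that $D\ge4d$.

The letter $C$ denotes a very general member of $\HH$. Auxiliary data attached
to $C$, such as a map to a curve or to a surface, belong to countably many
algebraic families. We may therefore assume that they vary in a single family
dominating $\HH$, with constant numerical invariants.

We use the following facts; see \cite{ACGH,BHPV}, and \cite{AC} for (F5).
\begin{itemize}
\item[(F1)] (Castelnuovo) If a curve of genus $p$ has a birational linear
series with $\sigma$ independent sections and degree at most $\ell$, then
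$p\le\sum_{i\ge1}\max(0,\ell-i(\sigma-2))$.
\item[(F2)] (Castelnuovo--Severi) If a curve of genus $p$ is birational to a
plane curve of degree $e$, and has a map of degree $f$ to a curve of genus
$q$, then $p\le fq+(f-1)(e-1)$.
\item[(F3)] (Hodge index) Let $Z$ be a nef class on a surface, with $Z^2>0$.
Then $A^2Z^2\le(AZ)^2$ for every class $A$, and $(AA')Z^2\le2(AZ)(A'Z)$ for nef
classes $A,A'$. If $F$ is a fiber of a fibration and $AF=0$, then $A^2\le0$.
\item[(F4)] Let $S$ be the minimal resolution of the normalization of a
projective surface, and $H$ the pullback of a hyperplane. Then $HE\ge1$ for
every $(-1)$-curve $E$. Hence, by the cone theorem, $K_S+H$ is nef unless
$S=\P^2$ and $H^2\le4$, or $S$ is a $\P^1$-bundle whose fibers have $H$-degree
one.
\item[(F5)] A family of integral curves on a smooth surface $Z$, whose general
member has normalization $C$, has dimension at most $h^0(K_C-K_Z|_C)$.
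\end{itemize}
Suppose $C$ maps birationally onto a curve in a smooth surface $Z$, and the
surfaces $Z$ that occur depend on at most $M$ parameters. Then (F5) gives
\begin{equation}\label{count}
m\le h^0(K_C-K_Z|_C)+M=g-1-K_ZC+h^0(K_Z|_C)+M.
\end{equation}

\begin{lem}\label{covers}
The curve $C$ is not isomorphic to a smooth plane curve, and has no map of
degree $2$ or $3$ to another curve.
\end{lem}

\begin{proof}
Smooth plane curves have $g+O(\sqrt g)$ moduli, which proves the first claim.
Suppose $\pi:C\to C'$ has degree $j\in\{2,3\}$, and $C'$ has genus $h$.
Counting branch points gives $m\le2g-2-(2j-3)(h-1)$. Thus
\begin{equation}\label{smallh}
h<g/3-\gamma\ \text{ if }j=2,\qquad 9h<g-3\gamma+3\ \text{ if }j=3.
\end{equation}
Put $\eta=-\deg\pi_*\O_C=g-1-j(h-1)$.

First assume that the general fiber of $\pi$ is not collinear, so $j=3$. Then
$\pi_*\O_C(1)$ is generically generated by global sections, and so
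$h^0(\O_C(1))\le d-\eta+3$. An embedding of $C$ is given by a line bundle and
four sections, so $4d\le D\le m+g+4(d-\eta+3)$. This gives $g\le9h+5$, contrary
to \eqref{smallh}.

Hence the fibers span lines, and define a map of some degree $e\ge1$ from $C'$
to the Grassmannian of lines. Such maps, with varying source, depend on at
most $4e+2h+1$ parameters. Indeed, in a general affine chart the map consists
of four functions $x_1,\dots,x_4$ with simple poles along a reduced divisor
$\Delta$ of degree $e$, such that $x_1x_4-x_2x_3$ has at most simple poles.
The pair $(C',x_1)$ depends on at most $2e+2h-2$ parameters, each of $x_2,x_3$
on at most $h^0(\Delta)\le e+1$, and then $x_4$ is determined up to a
constant.

The curve $C$ is embedded in the corresponding $\P^1$-bundle over $C'$. There
$C^2=2jd-j^2e$, and adjunction gives $\eta=(j-1)d-\binom j2e$. We have
\[
4d\le D\le4e+2h+1+h^0(\O_C(C)).
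\]
If $j=2$, then $C^2=4\eta$ and $4d=4e+4\eta$. By Riemann--Roch and Clifford's
theorem, $h^0(\O_C(C))\le\max(4\eta+1-g,2\eta+1)$. Hence
$\min(g,2\eta)\le2h+2$, contrary to \eqref{smallh}.

If $j=3$, then $C^2=3\eta>2g-2$ and $4d=6e+2\eta$, and the inequality becomes
$2e+h\le4$. So $C$ is a trisection of a ruling of a quadric $Q$. On a cone, a
smooth trisection has degree at most $7$, so $Q$ is smooth and $C$ has type
$(3,b)$. Both $\O_C(C)$ and $\O_C(2)$ are then nonspecial. So $H^1(N_C)=0$,
whereas $\HH$ is not regular.
\end{proof}

\begin{lem}\label{series}
Let $P$ be a line bundle on $C$ of degree $\ell$, with $0\le\ell\le g-1$, and
let $\sigma=h^0(P)$.
\begin{itemize}
\item[(i)] Either $\sigma\lesssim\ell/4$, or $\ell-2\sigma\gtrsim g/3$. In
particular, $\sigma\lesssim\ell/4$ if $\ell\le2g/3$.
\item[(ii)] If $|P|$ is birational and $\ell\le\ell_0$, where
$g/2\le\ell_0\le2g/3$, then $\sigma\lesssim(4\ell_0-g)/10$.
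\end{itemize}
\end{lem}

\begin{proof}
If $|P|$ is not birational, then $\sigma\le\ell/4+1$ by Lemma \ref{covers}.
Otherwise put $s=\sigma-2$ and apply (F1). If $s\ge\ell/3$, we get $g\le\ell$,
which is false. If $\ell/4\le s<\ell/3$, we get $g\le3(\ell-2s)$. This proves
(i). For (ii), the sum $\sum_{i\ge1}\max(0,\ell_0-is)$ decreases with $s$, and
equals $g$ at $s=(4\ell_0-g)/10$.
\end{proof}

\section{Construction of surfaces}
In this section, we show that $C$ moves in a large family on a surface. We
begin with two lemmas about determinants. In both, $Y$ is a smooth projective
curve over an algebraically closed field of characteristic zero, $R$ is its
function field, and $T\subset R^2$ is a subspace of dimension $t$ over the
ground field.

\begin{lem}\label{hopf}
If the determinants $\det(v,w)$ with $v,w\in T$ span a space of dimension
$a>0$, then $t\le a+1$.
\end{lem}

\begin{proof}
Take $0\ne v\in T$ and let $T_v=T\cap Rv\ne T$. The determinant induces a
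bilinear map on $T_v\times T/T_v$ without zero divisors. By Hopf's lemma
\cite[Chapter III]{ACGH}, its values span a space of dimension at least $t-1$.
\end{proof}

\begin{lem}\label{ranktwo}
Suppose $Y$ has genus $g\ge2$ and is not a double cover. Suppose that
$u\det(T,T)\subset H^0(K_Y)$ for a nonzero rational differential $u$. If
$t>2g/3+2$, then some $R$-line meets $T$ in dimension at least $t/2+1$.
\end{lem}

\begin{proof}
Assume there is no such line. Then $T$ generates a rank two sheaf
$E\subset R^2$, multiplication by $u$ embeds $\det E$ in $K_Y$, and $t\le g+1$
by Lemma \ref{hopf}. For $x\in Y$, let $\Lambda_x\subset T^*$ be the
two-dimensional subspace dual to the fiber of $E$. Let $T_n\subset T$ consist
of the sections of $E$ vanishing at general points $x_1,\dots,x_n$.

We claim that if $t-2n\ge2$, then $T_n$ has dimension $t-2n$ and spans $R^2$.
By induction $T_{n-1}$ spans $R^2$, which gives the dimension. Suppose $T_n$
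spans only a line $L$. Replacing $x_n$ by another general point gives a space
that meets $T_n$ nontrivially. So $L$ does not depend on $x_n$, and by
symmetry it depends on none of the points. Then
$\dim(T\cap L)=\dim T_n+n\ge t/2+1$, a contradiction.

Next we claim that if $t-2n\ge3$, the common zeros of $T_n$ form exactly the
divisor $x_1+\dots+x_n$. If $x_n$ were a multiple zero, the image of
$\Lambda_x$ in $T_{n-1}^*$ would have derivative zero at a general point. It
would be constant, forcing $\dim T_{n-1}=2$. So we only need to exclude a
further zero $y$. Take $n$ minimal such that $y$ exists.

The Pl\"ucker coordinates of the map $x\mapsto\Lambda_x$ span a subspace of
$H^0(K_Y)$ of dimension at least $t-1$. Its degree onto its image is therefore
at most $(2g-2)/(t-2)<3$, so it is birational. This shows $n\ge2$.

Fix $x_1,\dots,x_{n-2}$, write $a=x_{n-1}$ and $b=x_n$, and replace each
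$\Lambda_x$ by its image in $T_{n-2}^*$, which has dimension at least $7$. Then
$\Lambda_y\subset\Lambda_a\oplus\Lambda_b$, and by minimality $\Lambda_y$ lies
in neither summand. Three general spaces $\Lambda_x$ are independent, so the
algebraic function $y(a,b)$ depends on both variables. Thus $(a,y)$ is a
general pair, and $\Lambda_a\oplus\Lambda_y=\Lambda_a\oplus\Lambda_b$. Let
$\Lambda'_x$ denote the span of $\Lambda_x$ and its first derivative.
Differentiating the inclusion $\Lambda_b\subset\Lambda_a+\Lambda_y$ with $y$
held fixed, we get
\[
\Lambda_b'\subset\Lambda_a'+\Lambda_y=\Lambda_a'+\Lambda_b.
\]
So for fixed $a$, the space $\Lambda_a'+\Lambda_b$ does not depend on $b$, and
must be all of $T_{n-2}^*$. But its dimension is at most $6$. This proves the
claim.

Now take $n=\lfloor(t-3)/2\rfloor$ and $Z=x_1+\dots+x_n$. By the two claims, a
general $v\in T_n$ has zero divisor $Z$. Since $Z$ is general of degree at most
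$g$, we have $h^0(Z)=1$, and hence $T\cap Rv$ has dimension one. So
$u\det(v,T)$ is a subspace of $H^0(K_Y-Z)$ of dimension $t-1$. Therefore
$t-1\le g-n$, which gives $t\le2g/3+2$.
\end{proof}

When $C$ lies on a surface and is not contained in its singular locus, we
identify $C$ with its strict transform on any resolution.

\begin{prop}\label{surface}
There are an irreducible surface $\Sigma\subset\P^3$, a line bundle $P$ on $C$,
and integers $t_1>g/3$ and $t_2\ge0$ with the following properties.
\begin{itemize}
\item[(i)] The curve $C$ is a general member of a $t_1$-dimensional family of
curves of $\HH$ covering $\Sigma$, and $D\le g+t_1+t_2$.
\item[(ii)] We have $t_1\le h^0(K_C-P)$, $t_2\le h^0(P)$ and $t_2\le g/2$.
\item[(iii)] For a resolution $X$ of $\Sigma$, chosen independently of $C$, the
bundle $P-K_X|_C$ is effective.
\item[(iv)] If the Gauss map of $\Sigma$ is a morphism on $X$, there is a line
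bundle $G$ on $X$ with $GC\le2g-2$ and $t_2\le h^0(X,G-C)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $B$ be a smooth variety, \'etale over $\HH$ with its reduced structure. We
replace it by a smaller \'etale open set whenever necessary. Let
$\mathcal C\to B$ be the universal curve. By Serre duality, there are nonzero
maps $\varphi_b:N_{C_b}\to K_{C_b}$ varying algebraically with $b$. They induce
maps $\theta:T_bB\to H^0(K_{C_b})$. The kernels form a distribution $T$ of rank
$t\ge D-g>2g/3+2$.

Choose general affine coordinates $x,y,z$. A vector field $v$ on $B$ lifts
uniquely to a derivation of $\C(\mathcal C)$ with $v(x)=0$, and this lifting
preserves brackets. We can write
\[
\theta(v)=u\bigl(v(z)-\lambda v(y)\bigr),
\]
where $\lambda\in\C(\mathcal C)$ and $u$ is a nonzero rational relative
differential. So $T$ is defined by $v(z)=\lambda v(y)$, and $v\mapsto v(y)$ is
injective on $T$. For sections $v,w$ of $T$, we compute
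\begin{equation}\label{bracket}
\theta([v,w])=u\bigl(v(\lambda)w(y)-w(\lambda)v(y)\bigr).
\end{equation}
The left side is a regular differential on each fiber. Hence Lemma
\ref{ranktwo} applies to the pairs $(v(y),v(\lambda))$ on the geometric generic
fiber. It gives a function $\mu$ such that the equation $v(\lambda)=\mu v(y)$
defines a distribution $T'\subset T$ of rank $t_1\ge t/2+1$. Put $t_2=t-t_1$.
If $t_2>0$, then $t\le g+1$ by Lemma \ref{hopf}. So $t_2\le g/2$ in any case.

Let $v,w$ be sections of $T'$. By \eqref{bracket}, $[v,w]$ lies in $T$, and
\[
[v,w](\lambda)-\mu\,[v,w](y)=v(\mu)w(y)-w(\mu)v(y).
\]
On a fiber, the left side lies in a space of dimension $t_2$. Since
$t_1\ge t_2+2$, Lemma \ref{hopf} applied to the pairs $(v(y),v(\mu))$ shows
that it vanishes. Thus $T'$ is integrable.

Over a small leaf of $T'$, the map $\mathcal C\to\P^3$ has generic rank two,
because $v(z)=\lambda v(y)$. Near a general point, its image is a smooth
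surface germ $(\Sigma_0,o)$. Since $t_1\ge2$, infinitely many curves of the
leaf have a branch through $o$ in $\Sigma_0$. A form of degree $\nu$ whose
restriction to $\Sigma_0$ vanishes at $o$ to order greater than $\nu d$
contains all these curves, and so it vanishes on $\Sigma_0$. Hence the Zariski
closure of $\Sigma_0$ has Hilbert function $O(\nu^2)$. It is an irreducible
surface, and it contains every curve of the leaf.

The existence of a form of given degree vanishing along the formal leaf through
$b$ is a Zariski closed condition on $b$. So, after shrinking $B$, we get a
morphism $b\mapsto\Sigma_b$ that is constant on leaves. If $\Sigma_b$ is locally
the graph of $z=z_b(x,y)$, then $\lambda=\partial z_b/\partial y$ and
$\mu=\partial^2z_b/\partial y^2$ along $C_b$. It follows that the fibers of
this morphism have tangent spaces exactly $T'$. This proves (i).

Let $N'\subset N_C$ be the invertible subsheaf generated by $T'$, and put
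$P=K_C-N'$. Then $t_1\le h^0(N')$. By \eqref{bracket}, each $w\in T$ defines a
map $N'\to K_C$, which is zero only if $w\in T'$. This completes (ii). On $X$
we have $N'\subset N_{C/X}=K_C-K_X|_C$, which gives (iii).

For (iv), let $G$ be the quotient of the pullback of $T_{\P^3}$ by the bundle
of tangent planes of $\Sigma$. Along $C$, these planes give the kernel of
$\varphi$. So $G|_C$ is isomorphic to the image of $\varphi$, and $GC\le2g-2$.
The family of surfaces gives a normal displacement map $T_bB\to H^0(X,G)$ with
kernel $T'$. It sends $T$ to sections vanishing on $C$.
\end{proof}

From now on, we write $\ell=\deg P$ and $\sigma=h^0(P)$. Parts (i) and (ii) and
Riemann--Roch give
\begin{equation}\label{Dbound}
D\le2g-1-\ell+\sigma+t_2\le2g-1-\ell+2\sigma.
\end{equation}

\begin{cor}\label{degree}
We have $\ell\le2g/3$. Let $X$ be as in Proposition \ref{surface}(iii), and
put $k=K_XC$, so that $k\le\ell$ and $C^2=2g-2-k$.
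\begin{itemize}
\item[(i)] If $k<0$, then $4d\lesssim C^2$.
\item[(ii)] If $k\ge0$, then $4d\lesssim2g-k/2$, and hence
$d\lesssim\frac5{16}C^2$.
\item[(iii)] Suppose $k\ge0$. Let $H$ be the pullback of a plane to $X$, and
$F$ a nef divisor. If $HF\ge3$ then $CF\ge5$, and if $HF\ge4$ then $CF\ge7$.
\end{itemize}
\end{cor}

\begin{proof}
By \eqref{H} and \eqref{Dbound}, $\ell-2\sigma<g/3-\gamma$. The number
$\deg-2h^0$ is the same for $P$ and $K_C-P$. If $\ell\ge g$, Lemma
\ref{series}(i) applied to $K_C-P$ gives $t_1\lesssim g/4$, which is false. So
$\ell<g$, and the same lemma gives $\sigma\lesssim\max(0,\ell/4)$. It follows
that $\ell\le2g/3$. Also $4d\le D\lesssim2g-\ell/2$ if $\ell\ge0$, and
$4d\le2g-\ell$ if $\ell<0$. This proves (i) and (ii). By (F3) we have
$CF\ge(HF)C^2/(2d)$, and (iii) follows from (ii).
\end{proof}

In the next two sections, $S$ is the minimal resolution of the normalization
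of $\Sigma$. We write $K=K_S$, and $H$ for the pullback of a plane. We put
\[
k=KC,\qquad c=C^2=2g-2-k,\qquad e=H^2.
\]

\section{Surfaces of nonnegative Kodaira dimension}
The goal of this section is to show that $S$ is birationally ruled. Suppose it
is not. Let $S_0$ be its minimal model, with canonical class $K_0$, which we
also pull back to other models. Put $k_0=K_0C$ and $\chi=\chi(\O_{S_0})$. Then
$0\le k_0\le k\le\ell\le2g/3$, and $P-K_0|_C$ is effective. Let $M$ be the
number of parameters on which $S_0$ depends. By \eqref{count} and Lemma
\ref{series}(i),
\begin{equation}\label{nonruled}
m\le g-k_0+h^0(K_0|_C)+M\lesssim g-3k_0/4+M.
\end{equation}

\begin{lem}\label{elliptic}
If $S$ is not birationally ruled, then it is of general type.
\end{lem}

\begin{proof}
In Kodaira dimension zero, $M\le20$, and \eqref{nonruled} gives $m\lesssim g$.

In Kodaira dimension one, $S_0$ has an elliptic fibration over a curve of some
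genus $b$, with general fiber $F$ and with $n$ multiple fibers. By the
canonical bundle formula, $K_0\equiv\delta F$ with $\delta\ge\chi+2b-2+n/2$.
The Weierstrass model of the Jacobian fibration depends on at most
$10\chi+4b+O(1)$ parameters. Once this model and the $n$ points of the base are
given, there are countably many algebraic surfaces $S_0$
\cite[Chapter I]{FM}. Hence
\[
M\lesssim10\chi+4b+n\lesssim8\chi+2\delta\lesssim10\delta.
\]
We have $HF\ge3$, so $CF\ge5$ by Corollary \ref{degree}(iii). Also
$k_0=\delta\,CF$. If $CF\ge6$, then \eqref{nonruled} gives
$m\lesssim g+11k_0/12<5g/3$.

Suppose $CF=5$. Then $HF=3$. A general member of $|H|$ has genus
$1+(e+KH)/2\ge(e+3\delta)/2$, and by (F2) this genus is at most $3b+2e$. So
$e\ge\delta-2b\gtrsim\chi$. By (F3), $(3C-5H)^2\le0$, which gives
$25e\le30d-9c\lesssim3c/8$. Thus $\chi\lesssim3g/100$, and
\[
m\lesssim g-3k_0/4+2k_0/5+8\chi\lesssim5g/3.\qedhere
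\]
\end{proof}

The next estimate is a variant of a bound of Catanese \cite{Cat}.

\begin{lem}\label{gtmoduli}
If $S_0$ is of general type, then $M\lesssim10\chi+K_0^2\lesssim6K_0^2$.
\end{lem}

\begin{proof}
Surfaces with $K_0^2\le4$ form a bounded family. So we may assume $K_0^2\ge5$.
Then $|2K_0|$ is free \cite[Chapter VII]{BHPV}, and its general member $Y$ is
smooth of genus $3K_0^2+1$. The bundle $\Omega^1(-K_0)=T_{S_0}$ has no
sections, so $H^0(\Omega^1(K_0))$ restricts injectively to $Y$.

If these sections generate a sheaf of rank two, their determinants on $Y$ lie
in $H^0(K_Y)$, and Lemma \ref{hopf} gives $h^0(\Omega^1(K_0))\le3K_0^2+2$.
Otherwise they lie in an invertible subsheaf $L$. Since $\Omega^1$ is
semistable with respect to $K_0$ \cite{Eno}, we have $LY\le3K_0^2$, and the
same bound holds. By Riemann--Roch and Serre duality,
\[
M\le h^1(T_{S_0})=10\chi-2K_0^2+h^0(\Omega^1(K_0))\le10\chi+K_0^2+2.
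\]
The second estimate follows from Noether's inequality.
\end{proof}

\begin{prop}\label{isruled}
The surface $S$ is birationally ruled.
\end{prop}

\begin{proof}
Otherwise it is of general type. By (F3),
\begin{equation}\label{Ksq}
K_0^2\lesssim k_0^2/(2g-\ell).
\end{equation}
We consider three cases.

{\it Case 1: $|P|$ is not birational.} We claim $K_0^2\gtrsim4p_g$, where we
may assume $p_g\ge5$. If the canonical map is composed with a pencil, then
$K_0^2\ge4p_g-7$ by a theorem of Horikawa \cite{Hor} (see also \cite{Xiao}).
Suppose its image is a surface. Its restriction to $C$ is given by a subseries
of $|P|$, so it has degree at least $4$ onto its image, by Lemma \ref{covers}.
Since $C$ passes through a general point, the canonical map has degree at least
$4$, and $K_0^2\ge4(p_g-2)$. This proves the claim.

Lemma \ref{gtmoduli} now gives $M\lesssim\frac72K_0^2$. By \eqref{nonruled} and
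\eqref{Ksq},
\[
m\lesssim g-\frac{3k_0}4+\frac{21k_0^2}{8g}.
\]
The right side is convex in $k_0$, and its values at $0$ and $2g/3$ are $g$ and
$5g/3$. This contradicts \eqref{H}.

{\it Case 2: $|P|$ is birational and $\ell\le0.514g$.} Lemma \ref{series}(ii)
gives $h^0(K_0|_C)\le\sigma\lesssim0.1056g$. Using convexity on
$0\le k_0\le0.514g$, we get
\[
m\lesssim1.1056g-k_0+\frac{6k_0^2}{1.486g}<1.66g,
\]
again a contradiction.

{\it Case 3: $|P|$ is birational and $\ell>0.514g$.} Take $X$ and $G$ as in
Proposition \ref{surface}(iv). Let $Q$ be the moving part of $|G-C|$, and
$r=h^0(Q)$. By \eqref{H}, \eqref{Dbound} and Lemma \ref{series}(ii),
\begin{equation}\label{rlarge}
r\ge t_2\ge3\ell/5-7g/30\ge0.146\ell.
\end{equation}
On $X$, the curve $C$ is nef with $C^2\ge2g-2-\ell$. Hence $QC\le\ell$, and by
(F3),
\begin{equation}\label{Qsq}
Q^2\le\frac{\ell^2}{2g-2-\ell}\le\frac{12}5r,\qquad Q^2\lesssim g/3.
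\end{equation}
For the bound by $12r/5$, use \eqref{rlarge} and the fact that the concave
function $(3s/5-7/30)(2-s)-5s^2/12$ is positive at $s=0.514$ and at $s=2/3$.

Let $F$ be a general member of a family of irreducible curves covering $X$. It
has geometric genus at least two and maps birationally into $\P^3$, so
$HF\ge4$. By Corollary \ref{degree}(iii),
\begin{equation}\label{seven}
CF\ge7.
\end{equation}
If $|Q|$ were composed with a pencil, this would give $7(r-1)\le QC\le\ell$,
contrary to \eqref{rlarge}. So $|Q|$ maps $X$ onto a surface
$Y\subset\P^{r-1}$ of degree $\delta\ge r-2$. By \eqref{Qsq}, the degree of
this map is one or two. Let $p$ be the geometric genus of a general hyperplane
section of $Y$. By (F1),
\begin{equation}\label{pbound}
p\lesssim\delta-r+\max(0,\delta-2r).
\end{equation}

Suppose the map is birational. On a model where it is a morphism, the pullback
$L$ of a hyperplane satisfies $L^2=\delta$ and $K_0L\le2p-2-\delta$. Since
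$\delta\le12r/5$, \eqref{pbound} gives $K_0L\lesssim\delta/2$. By (F3),
$K_0^2\lesssim\delta/4\lesssim g/12$. Then $m\lesssim g+6K_0^2\lesssim3g/2$.

Suppose the map has degree two. Then $\delta\le6r/5$ and $\delta\lesssim g/6$,
and $p\lesssim\delta/6$. Let $Y'$ be the minimal resolution of the
normalization of $Y$, and $L$ the pullback of a hyperplane. Since
$K_{Y'}L=2p-2-\delta\lesssim-2\delta/3$, the surface $Y'$ is birationally
ruled. So $K_{Y'}^2\le9$, and $(K_{Y'}+L)^2\lesssim-\delta/3$ is negative. By
(F4), $Y'$ is a $\P^1$-bundle over a curve of genus $p$, with fibers $F'$
satisfying $LF'=1$. Its canonical class is numerically
$-2L+(\delta+2p-2)F'$.

By Lemma \ref{covers}, $C$ maps birationally to a curve $C'\subset Y'$, and
$LC'\le\ell$. Let $F\subset X$ be a component of the strict transform of a
general $F'$. Any $\lfloor(r-1)/2\rfloor$ lines lie in a hyperplane, so $CF$ is
bounded by an absolute constant. Hence $F^2=0$ by (F3), and the curves $F$ have
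no base points. Now \eqref{seven} gives $C'F'\ge7$. Using \eqref{rlarge}, we
get
\[
-K_{Y'}C'\lesssim2\ell-7r\le0.51g.
\]
So $h^0(K_C-K_{Y'}|_C)\lesssim1.51g$. The surfaces $Y'$ depend on at most
$6p\lesssim g/6$ parameters, and in fact
$-K_{Y'}C'\lesssim0.51g-14p$ by the same computation. Thus \eqref{count} gives
\[
m\lesssim g+\max(0,\,0.51g-14p)+6p\lesssim1.51g.
\]
For both degrees, we have contradicted \eqref{H}.
\end{proof}

\section{Ruled surfaces}\label{ruled}
In this section, we show that $S$ cannot be birationally ruled either. Suppose
it is, and let $q$ be its irregularity. By Lemma \ref{covers}, $S\ne\P^2$. So
$S$ has a {\it ruling}, that is, a morphism to a curve of genus $q$ with
general fiber $F\cong\P^1$.

\begin{lem}\label{pairs}
Every ruling satisfies $CF\ge4$. If we set
\[
\Theta=g-k+\max(0,k/4)-2K^2-10q,
\]
then $m\lesssim\Theta$ and $4d\lesssim\Theta+q+4h^0(S,H)$.
\end{lem}

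\begin{proof}
If $CF=1$, the curves in Proposition \ref{surface}(i) are all isomorphic to the
base of the ruling. Then $m\le D-t_1\le g+t_2\le3g/2$, which is false. So
$CF\ge4$ by Lemma \ref{covers}.

Restriction to $F$ shows that $T_S(-C)$ and $\Omega^1_S(K)$ have no sections. A
vector field tangent to $C$ vanishes along $C$, so $h^0(T_S(-\log C))=0$, and
by duality $h^2(T_S)=0$. The sequence
$0\to T_S(-\log C)\to T_S\to\O_C(C)\to0$ then gives
\[
h^1(T_S(-\log C))\le h^0(\O_C(C))-\chi(T_S)
=g-1-k+h^0(K|_C)-2K^2+10(1-q).
\]
By Lemma \ref{series}(i), this is at most $\Theta+O(1)$. It bounds the number
of parameters of the pairs $(S,C)$, and hence $m$. To recover $C\subset\P^3$
from the pair, it is enough to choose the line bundle $H$ and four sections.
This bounds $D$, and hence $4d$.
\end{proof}

\begin{lem}\label{notbundle}
The surface $S$ is not a $\P^1$-bundle. Hence $A=K+H$ is nef.
\end{lem}

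\begin{proof}
Suppose it is a $\P^1$-bundle. Let $s$ be the rational class with $s^2=0$ and
$sF=1$, and write $C\equiv js+bF$, with $j\ge4$ and $b>0$. Then
\[
K^2=8(1-q),\qquad k=2j(q-1)-2b,\qquad g-1=(j-1)b+j(q-1).
\]
If $q\ge1$, then $b\le g/3$, $-k\le2b$ and $6(q-1)\le3k/4+3b/2$. These give
$\Theta\lesssim g+2b\le5g/3$.

If $q=0$, then $g=(j-1)(b-1)$ and $\Theta\lesssim g+2(b+j)$. For $j\le7$, this
gives $\Theta\lesssim5g/3$. For $j\ge8$, we have $b\ge4$. Indeed, on the
Hirzebruch surface $\mathbb F_n$ with $n\ge1$ we have $b\ge jn/2$, and on
$\mathbb F_0$ the number $b$ is the degree of $C$ on the other ruling. Then
$(j-4)(b-4)\ge0$ gives $3(b+j)\le g+15$, and again $\Theta\lesssim5g/3$.

This contradicts \eqref{H}. The last assertion follows from (F4).
\end{proof}

To estimate $\Theta$ in the remaining cases, we need to bound $K^2$ from below.

\begin{lem}\label{lower}
At least one of the following holds:
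\[
\mathrm{(a)}\ \ K^2+KH+2e\gtrsim-4q;\qquad\qquad
\mathrm{(b)}\ \ (K+H/39)(K+H)\ge0.
\]
\end{lem}

\begin{proof}
Successively contract $(-1)$-curves on which $K+H/39$ is negative. The image of
$H$ stays nef. If the image of $K+H/39$ eventually becomes nef, then $K+H/39$
is pseudoeffective on $S$, and (b) holds. Otherwise, by the cone theorem, we
reach a $\P^1$-bundle whose fibers have $H$-degree less than $78$, or a plane
whose lines have $H$-degree less than $117$. In the latter case, consider the
lines through the last point that was blown up. Either way, $S$ has a ruling
with $f=HF<117$.

Since $KF=-2$, every singular fiber contains a $(-1)$-curve of $H$-degree at
most $f/2$. Contract such curves until we reach a $\P^1$-bundle, and let
$n_1,\dots,n_v$ be their degrees at the time of contraction. We have $n_i\ge1$:
this holds for the $(-1)$-curves of $S$ by (F4), and a curve that meets a
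contracted curve acquires positive degree. Also $v\ge1$ by Lemma
\ref{notbundle}, so $f\ge2$ and $1\le n_i\le f-1$. Write the image of $H$ as
$fs+bF$, with $s$ as in the previous proof. Then
\[
K^2=8(1-q)-v,\qquad KH=2f(q-1)-2b+\sum n_i,\qquad e=2fb-\sum n_i^2.
\]
Applied to a general member of $|H|$, the inequality (F2) becomes
\[
2b\le2e+\sum\frac{n_i(n_i-1)}{f-1}.
\]
Therefore
\[
K^2+KH+2e\ge(2f-8)(q-1)+\sum(n_i-1)\Bigl(1-\frac{n_i}{f-1}\Bigr).
\]
The sum is nonnegative and $2\le f<117$, so (a) holds.
\end{proof}

\begin{prop}\label{notruled}
The surface $S$ is not birationally ruled.
\end{prop}

\begin{proof}
We show that $\Theta\lesssim5g/3$, which contradicts \eqref{H} by Lemma
\ref{pairs}.

{\it Case 1: $k\ge0$.} Here $k\le2g/3$ and $4d\lesssim2g-k/2$. Under (a), we
have
\[
7K^2+(K+4H)^2=8(K^2+KH+2e)\gtrsim-32q.
\]
By (F3), $(K+4H)^2\le(k+4d)^2/c$. Since $64/7<10$, we obtain
\[
\Theta\lesssim g-\frac{3k}4+\frac27\cdot\frac{(2g+k/2)^2}{2g-k}.
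\]
The right side is convex in $k$, with values $11g/7$ at $k=0$ and $5g/3$ at
$k=2g/3$. Under (b), we have
\[
\tfrac{29}{10}K^2+(K+2H)^2\ge\tfrac{39}{10}(K+H/39)(K+H)\ge0,
\]
and in the same way,
\[
\Theta\lesssim g-\frac{3k}4+\frac{20}{29}\cdot\frac{(g+3k/4)^2}{2g-k}.
\]
This is also convex, and its values at the endpoints are $39g/29$ and
$193g/116$. Both are less than $5g/3$.

{\it Case 2: $k<0$.} Put $x=d/c$ and $y=-k/c$. Since $AC\ge0$, we have
$0<y\le x$, and Corollary \ref{degree}(i) gives $x\le3/10$. We first show that
$x\le1/5$. We will use the identity
\begin{equation}\label{Kid}
-2K^2=4AH-2A^2-2e.
\end{equation}
A general member of $|H|$ has genus $1+AH/2$. Restricting to it, and using
Clifford's theorem and Riemann--Roch, we get
$4h^0(H)\lesssim\max(2e,\,4e-2AH)$. So
\[
-2K^2+4h^0(H)\lesssim\max(4AH-2A^2,\ 2AH+2e).
\]
Condition (a) says $A^2\gtrsim AH-2e-4q$, and (b) says
$A^2\ge\frac{38}{39}AH$. As $A^2\ge0$, in both cases the maximum is at most
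$3AH+2e+4q+O(1)$. Moreover, by (F3),
\[
3AH+2e\le(3A+4H)^2/8\le c(7x-3y)^2/8.
\]
Since $g-k=c(1+y)/2+1$, the bound on $4d$ in Lemma \ref{pairs} gives
\[
\frac{1+y}2+\frac{(7x-3y)^2}8-4x\ge-O(1/c).
\]
The left side is convex, and it is less than $-1/20$ at each of the four
vertices of the region $1/5\le x\le3/10$, $0\le y\le x$. Hence $x\le1/5$.

By \eqref{Kid} and (F3), $-2K^2\le4AH\le8c\,x(x-y)$. Since
$2g=c(1-y)+2$, we conclude that
\[
\Theta-\frac{5g}3\lesssim c\Bigl(\frac{4y}3+8x(x-y)-\frac13\Bigr).
\]
The expression in parentheses is linear in $y$. For $x\le1/5$, it is negative
at $y=0$ and at $y=x$.
\end{proof}

\section{Proof of the main theorem}
We now combine the previous two sections, and then check that the coefficient
$5/3$ is attained.

\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma$ large enough for all the estimates above. If a component that is
not regular satisfied \eqref{H}, Proposition \ref{surface} would produce a
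surface $\Sigma$ whose resolution is birationally ruled by Proposition
\ref{isruled}, and is not birationally ruled by Proposition \ref{notruled}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bn}]
A nondegenerate curve of genus $g\ge2$ has a finite stabilizer in
$\mathrm{PGL}_4$. So a regular component containing such a curve has at most
$4d-15=3g-3+\rho$ moduli. Any other component has at most $5g/3+\gamma$.
\end{proof}

\begin{ex}\label{sharp}
Let $C$ be a smooth curve of type $(4,b)$ on a smooth quadric $Q$, with
$b\ge4$. Then $d=b+4$ and $g=3(b-1)$. The K\"unneth formula gives
$h^0(\O_C(C))=5b+4$ and $h^0(\O_C(2))=9$, so $h^0(N_C)\le5b+13$. As $Q$ varies,
these curves form a family of exactly this dimension. Its closure is therefore
a component, of dimension $5b+13>4d$. The K\"unneth formula also gives
$h^0(T_Q|_C)=6$. Hence the map from the linear system $|C|$ on $Q$ to $\M_g$
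has six-dimensional fibers, and the component has
\[
5b-2=5g/3+3
\]
moduli. Its image in $\M_g$ has codimension $4g/3-6$.
\end{ex}

\end{document}
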